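\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\tcons}{\tau_{\mathrm{cons}}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Pathwise description of symmetry breaking\\ on sparse expander graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
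\noindent
Majority-type dynamics on an expander graph are known to amplify a
sufficiently large initial bias. We describe what happens without such a bias.
We show that the 2-Choices and 3-Majority rules with two opinions reach
consensus in $O(\log n)$ rounds from every initial configuration, on every
$n$-vertex graph with comparable degrees whose nontrivial random-walk
eigenvalues are smaller in modulus than an absolute constant. This includes
graphs of bounded degree, whereas earlier results required degrees of order
$\sqrt n$. We also show that the Ising Glauber dynamics, started from
independent fair spins, mixes in time $O(\log n)$ on random $d$-regular graphs
for $(1+\gamma)/d\le\beta\le c(\gamma)/\sqrt d$, although its worst-case mixing
time is exponential there. Both results follow from an estimate, with explicit
exponent, on the first exit time from a neighbourhood of the balanced state.
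\end{abstract}

\leftline{\small 2020 {\it Mathematics Subject Classification.\/} 60K35,
68W15 (primary), 60J27, 82C20 (secondary).}

\section{Introduction}

Many systems consist of $n$ units which sit on the vertices of a graph, take
one of two values, and tend to imitate their neighbours. On the complete
graph, the difference $m_t$ between the proportions of the two values obeys a
recursion of the form
\begin{equation}\label{i1}
m_{t+1}=H(m_t)+\text{noise of order }n^{-1/2},
\end{equation}
where $H$ is odd. If imitation is strong enough, the system is beyond a
pitchfork bifurcation. The origin is unstable, the noise is amplified
exponentially, and one of two stable states is selected in a time of order
$\log n$. We ask whether this remains true when each unit has only a few
neighbours. The natural setting is that of expanders, that is, graphs on which
all nontrivial eigenvalues of the random walk have modulus at most a small
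number $\lambda$.

The question has been studied for two kinds of dynamics. The first kind comes
from distributed computing, see \cite{BCN} for a survey. In each round, every
vertex adopts the majority opinion among three random neighbours
(\emph{3-Majority}), or among itself and two random neighbours
(\emph{2-Choices}). On the complete graph, Doerr et al.\ \cite{DGMSS} proved
that 2-Choices reaches consensus in $O(\log n)$ rounds. Cooper, Els\"asser and
Radzik \cite{CER} obtained the same bound on regular expanders, given an
initial bias of order $\lambda$, and the required bias was lowered to order
$\lambda^2$ in \cite{CERRS}. Arbitrary initial configurations were treated by
Schoenebeck and Yu \cite{SY} for asynchronous rules on dense random graphs. The
strongest result known to us is due to Shimizu and Shiraga \cite{SS2}. It
assumes $\lambda=O(n^{-1/4})$, which forces degrees of order at least $\sqrt
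n$. The sparser case, and in particular the case of bounded degree, was left
open.

The second kind is the Glauber dynamics of the ferromagnetic Ising model below
its critical temperature. Passing from one phase to the other takes an
exponentially long time. A start from independent fair spins, however, gives
both phases their correct weights, and so one may hope for rapid convergence
from this start. On the complete graph the behaviour is well understood
\cite{DLP,BGZ}. On random regular graphs, Gheissari and Sinclair \cite{GS}
proved rapid mixing at low temperature from a mixture of the two ground states.
Gheissari, Sly and Sohn \cite{GSS} proved rapid convergence to one phase for
$\beta\gtrsim(\log d)/d$, from initial states with a bias proportional to $n$.
For interactions which are close to low rank, other sampling algorithms
\cite{KLR} and initial states drawn from equilibrium samples \cite{KLV} have
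been analysed. We know of no result on logarithmic mixing from the disordered
start on such graphs below the critical temperature.

The obstacle is the same in both cases. On an expander, $m_t$ is not a Markov
process, and near the origin \eqref{i1} holds only up to an error of order
$\lambda^2$. This error depends on the whole configuration and has no definite
sign. When $\lambda\gg n^{-1/4}$ it can exceed the noise, and might therefore
hold the system near the origin.

Our starting point is the treatment of a noisy pitchfork bifurcation by
Berglund and Gentz \cite{BG}. They consider a one-dimensional diffusion with
noise intensity $\sigma$. Inside a domain $\cD$ around the unstable branch,
they bound its paths from below by a linear process with a smaller growth rate,
driven by the same noise. A small-ball estimate shows that this process remains
in $\cD$ with probability at most of order $\sigma^{-1}$ times the inverse
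growth factor. The argument is restarted by the Markov property, and paths
which have left $\cD$ are shown to follow the deterministic motion.

We use this scheme with $\sigma=n^{-1/2}$, but apply the comparison to the
\emph{difference of two ordered paths}. The error in \eqref{i1} then no longer
acts as a forcing term. Instead, it produces a small set of vertices at which
differences are not amplified. We condition on the whole lower path, which
makes this set deterministic, and show that on an expander it cannot stop the
growth. This leads to the following picture.
\begin{itemize}
\item From any initial configuration, the paths leave a neighbourhood $\cD$ of
the balanced state in a time of order $\log n$ (Theorem~\ref{t_escape}).
\item If $\lambda$ is below an absolute constant, both voting rules reach
consensus in $O(\log n)$ rounds (Theorem~\ref{t_cons}). As $\lambda\to0$, the
constant in front of $\log n$ tends to $1/(2\log\frac32)$, which is optimal for
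3-Majority (Proposition~\ref{p_lower}).
\item From any initial configuration, the Glauber dynamics approaches a mixture
of the two phases in time $O(\log n)$. From the disordered start, it approaches
the Gibbs measure (Theorem~\ref{t_ising}).
\end{itemize}

Several other ingredients have precedents. Two coupled trajectories are used in
\cite{JGNKJ} to show that the set of points which stay near a saddle is thin.
Anti-concentration is deduced from a statistically undetectable perturbation in
\cite{Ch}. Our growth estimate is related to the bounds of \cite{AFWZ} for
expander walks confined to large sets. The last step for the Ising model is a
discrete version of the gradient estimate of Bakry and \'Emery \cite{BE}.

Section~\ref{s_results} states the results and discusses their limits. The
escape estimate is proved in Section~\ref{s_escape}, and the motion after the
escape is analysed in Section~\ref{s_after}. An appendix collects two auxiliary
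lemmas.

\section{Statement of results}\label{s_results}

\subsection{Preliminaries}

Let $G$ be a connected simple graph with vertex set $V$, $|V|=n$. We write $P$
for the transition matrix of the simple random walk, $\pi$ for its reversible
probability measure, and $K$ for the ratio of the largest to the smallest
degree. Thus $1/(Kn)\le\pi(v)\le K/n$. We set $\pi(f)=\sum_v\pi(v)f(v)$ and
denote the norm of $L^2(\pi)$ by $\|\cdot\|$. Let $\lambda$ be the smallest
number such that
\begin{equation}\label{gap}
\|Pf-\pi(f)\|\le\lambda\|f-\pi(f)\|\qquad\text{for all }f:V\to\mathbb R.
\end{equation}
A configuration $\xi\in\{0,1\}^V$ has \emph{density} $a=\pi(\xi)$,
\emph{magnetization} $m=2a-1$ and \emph{local densities} $x=P\xi$. By
\eqref{gap}, every configuration satisfies
\begin{equation}\label{local}
\|x-a\|^2\le\lambda^2a(1-a)\le\lambda^2/4.
\end{equation}

To \emph{update} a vertex $v$, we draw a new independent \emph{mark} $U$,
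uniform on $[0,1]$. The new value of $v$ is $1$ if $U$ is at most the
\emph{threshold} $F(\xi(v),x(v))$, and $0$ otherwise. We consider the following
dynamics.
\begin{itemize}
\item \emph{Voting.} Time is discrete, and all vertices are updated
simultaneously in each round, with
\[
F(i,x)=3x^2-2x^3\quad\text{(3-Majority)}\qquad\text{or}\qquad
F(i,x)=x^2+2ix(1-x)\quad\text{(2-Choices)}.
\]
These are the rules of the introduction, with neighbours sampled with
replacement. For these rules we set $b=1$.
\item \emph{Glauber dynamics.} The graph is $d$-regular, $\beta>0$ is the
inverse temperature, and $b=\beta d$. Each vertex is updated at the rings of
its own Poisson clock of rate one, with
\[
F(i,x)=F(x)=\tfrac12\bigl[1+\tanh(b(2x-1))\bigr].
\]
This process is reversible for the Gibbs measure
$\mu(\xi)\propto\exp\{\beta\sum(2\xi(u)-1)(2\xi(v)-1)\}$, where the sum runs
over the edges $\{u,v\}$.
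\end{itemize}
In all cases $F$ is nondecreasing in both arguments, and the law of the
dynamics is invariant under $\xi\mapsto1-\xi$. We write $a_t$ and $m_t$ for the
density and magnetization of the configuration $\xi_t$ at time $t$. Logarithms
are natural, $y\wedge z=\min\{y,z\}$, and empty products equal $1$. Positive
constants $c$ and $C$ may change from line to line.

\subsection{Escape from the balanced state}

For $\delta>0$ we introduce the domain $\cD$ and its first exit time,
\begin{equation}
\cD=\{\xi:\ b|m|\le\delta\},\qquad\tau_\cD=\inf\{t\ge0:\ \xi_t\notin\cD\}.
\end{equation}

\begin{theorem}[Escape from $\cD$]\label{t_escape}
For the voting rules, let $0<\kappa<\log\frac32$. For the Glauber dynamics, let
$0<\kappa<\gamma\le1$ and assume $b\ge1+\gamma$. There exist
$\delta\in(0,\frac18]$ and $\lambda_0>0$, depending only on $\kappa$ and
$\gamma$, such that if $b\lambda\le\lambda_0$, then for every initial
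configuration and all $t\ge0$,
\begin{equation}\label{escape}
\fP\{\tau_\cD>t\}\le C\bigl(n^{1/4}\e^{-\kappa t/2}+n^{-1/5}\bigr).
\end{equation}
The constant $C$ depends only on $\kappa$, $\gamma$ and $K$.
\end{theorem}

The first term becomes small when $n^{-1/2}\e^{\kappa t}\gg1$, as \eqref{i1}
suggests. Decreasing $\delta$ can only decrease $\tau_\cD$, so the estimate
holds for all smaller $\delta$ as well.

\subsection{Consensus}

Let $\tcons$ be the first round in which all vertices agree, and set
$\alpha=1/(2\log\frac32)$.

\begin{theorem}[Consensus]\label{t_cons}
For every $\eps\in(0,1]$ there exist $\lambda_0,c_0>0$, depending only on
$\eps$, with the following property. If $\lambda\le\lambda_0$ and $n\ge
n_0(\eps,K)$, then for both voting rules, every initial configuration and every
integer $j\ge1$,
\begin{equation}\label{cons}
\fP\bigl\{\tcons>j(\alpha+\eps)\log n\bigr\}\le n^{-c_0j}.
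\end{equation}
\end{theorem}

For fixed $d\ge3$, a uniformly random $d$-regular graph has $\lambda\le2/\sqrt
d$ with probability tending to one \cite{Fr}. Thus the theorem applies to it as
soon as $d$ exceeds an absolute constant. For $np\ge2\log n$, the
Erd\H os--R\'enyi graph $G(n,p)$ has, with probability tending to one, $K=O(1)$
by Chernoff's bound and $\lambda=O((np)^{-1/2})$ by \cite{HKP}. Thus the
theorem applies to it with every $\eps$.

\begin{prop}[Lower bound]\label{p_lower}
Let the initial values be independent and fair. Then, whatever the value of
$\lambda$,
\[
\fP\{\tcons\le t\}\le CK^2\Lambda^{2t}/n,
\]
where $C$ is a numerical constant, $\Lambda=\frac32$ for 3-Majority and
$\Lambda=\frac52$ for 2-Choices.
\end{prop}

Hence the order $\log n$ is optimal for both rules, and the constant $\alpha$
is optimal for 3-Majority.

In the \emph{median rule} of \cite{DGMSS}, vertices hold real numbers, and each
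one adopts the median of its own value and those of two random neighbours. For
every $y$, the indicators of the values exceeding $y$ follow the 2-Choices
rule. At most $n-1$ levels $y$ matter, so a union bound in \eqref{cons} with
$j=\lceil2/c_0\rceil$ gives the following.

\begin{cor}[Many values]
There are absolute constants $\lambda_0,C>0$ such that if
$\lambda\le\lambda_0$ and $n\ge n_0(K)$, the median rule reaches consensus from
any initial values within $C\log n$ rounds, with probability at least $1-1/n$.
\end{cor}

\subsection{Phase ordering}

Let $\mu^\pm$ be the Gibbs measure conditioned on $\pm m>0$, and let
$\|\cdot\|_{\rm TV}$ denote the total variation distance.

\begin{theorem}[Phase ordering]\label{t_ising}
Let $\gamma\in(0,1]$ and $q>0$. There exist $\lambda_0=\lambda_0(\gamma)>0$ and
$C,n_0$, depending only on $\gamma$ and $q$, with the following property. Let
$G$ be $d$-regular with $n\ge n_0$ and $d\le n/2$, and assume
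\begin{equation}\label{range}
1+\gamma\le\beta d\le\lambda_0/\lambda.
\end{equation}
Then for every initial distribution and every $t\ge C\log n$, there is a
$p\in[0,1]$ such that
\begin{equation}\label{mixture}
\bigl\|\fP\{\xi_t\in\cdot\}-p\mu^+-(1-p)\mu^-\bigr\|_{\rm TV}\le n^{-q}.
\end{equation}
If the initial distribution is invariant under $\xi\mapsto1-\xi$, for instance
if it is uniform, then
\begin{equation}\label{mixing}
\bigl\|\fP\{\xi_t\in\cdot\}-\mu\bigr\|_{\rm TV}\le n^{-q}.
\end{equation}
\end{theorem}

Time $C\log n$ corresponds to $O(n\log n)$ single-site updates. On random
$d$-regular graphs, \eqref{range} covers the interval
\[
\frac{1+\gamma}d\le\beta\le\frac{\lambda_0}{2\sqrt d},
\]
while the critical value is $\operatorname{artanh}\frac1{d-1}\sim\frac1d$.
Under \eqref{range}, the worst-case mixing time is at least $\e^{cn}$, by
\eqref{stay} below. For bounded $\beta d$, the order $\log n$ in \eqref{mixing}
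is optimal (Remark~\ref{r_lower}).

\subsection{Discussion}

A spectral gap alone does not suffice for Theorem~\ref{t_cons}. On dense graphs
with two communities, both rules can need exponentially many rounds although
$\lambda$ is bounded away from $1$ \cite{SS1}. Thus the hypothesis
$\lambda\le\lambda_0$ is of the right form. We do not determine the best
$\lambda_0$, and our proof does not cover small degrees such as $d=3$. It also
relies on monotonicity, and therefore says nothing on 3-Majority with more than
two opinions.

For the Ising model, Theorem~\ref{t_ising} settles the question of the
disordered start in the range \eqref{range} only. The immediate vicinity of the
critical point at fixed $d$ remains open. So does the range
$\beta\gg d^{-1/2}$, in which the local fields of a balanced configuration need
no longer be small.

\section{The motion near the balanced state}\label{s_escape}

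This section contains the proof of Theorem~\ref{t_escape}. In
Section~\ref{ss_growth} we show that a random set which reproduces in a fixed
environment grows exponentially, provided the environment is favourable on
average. In Section~\ref{ss_two} we apply this to the set on which two ordered
paths disagree, and conclude that they are unlikely both to remain in $\cD$.
Section~\ref{ss_one} turns this into an estimate for a single path.

\subsection{Growth in a fixed environment}\label{ss_growth}

Fix parameters $1<\rho<\rho_1$, $\eta,\theta\in(0,1]$, $M\ge1$ and
$L\in\mathbb N$. An \emph{environment} of length $T\ge1$ is a family of
deterministic functions $R_t,S_t:V\to[0,M]$ and $N_t:V\to[0,1]$, for $0\le t\le
T+L$. We call it \emph{favourable} if
\begin{equation}\label{fav}
\sum_{j=1}^L\rho_1^{-j}\,
\pi\bigl(R_tS_{t+1}\cdots S_{t+j-1}N_{t+j}\bigr)\ge1+\eta
\qquad\text{for }0\le t<T.
\end{equation}
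One may think of $R$, $S$ and $N$ as the ability of a vertex to receive, to
keep and to pass on a disagreement.

\begin{prop}\label{p_growth}
There exist $a_*,\lambda_1>0$, depending only on the above parameters, and
$c,C>0$, depending also on $K$, such that the following holds for
$\lambda\le\lambda_1$ in every favourable environment. Let
$h_0\ge\rho^{-(T-1)}$, and let $D_1,\dots,D_T$ be random subsets of $V$ such
that
\begin{itemize}
\item the events $\{v\in D_1\}$ are independent, with probabilities at least
$h_0R_0(v)$;
\item given $D_1,\dots,D_t$, the events $\{v\in D_{t+1}\}$ are independent,
with probabilities at least
\begin{equation}\label{repro}
S_t(v)\one_{D_t}(v)+R_t(v)\bigl[P(N_t\one_{D_t})(v)\wedge\theta\bigr].
\end{equation}
\end{itemize}
Then
\[
\fP\Bigl\{\max_{1\le t\le T}\pi(D_t)\le a_*\Bigr\}\le C\e^{-cnh_0}.
\]
\end{prop}

The size of $D_t$ need not grow in expectation, because $D_t$ may lie in an
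unfavourable part of the graph. We therefore measure it with weights $w_t$
which are computed from the future of the environment.

\begin{proof}\hfill
\begin{enumerate}
\item Let $B=LM^L$. Set $z_t\equiv1$ for $t\ge T$, and define for
$t=T-1,\dots,0$, in this order,
\[
w_{t+1}=\sum_{j=1}^L\rho_1^{-j}S_{t+1}\cdots S_{t+j-1}N_{t+j}z_{t+j},
\qquad y_t=R_tw_{t+1},\qquad z_t=\one_{\{Py_t\ge1\}}.
\]
The functions $w_{t+1}$ and $y_t$ take values in $[0,B]$. Separating the term
$j=1$ gives
\begin{equation}\label{sub}
N_tz_t\le\rho_1w_t\le N_tz_t+S_tw_{t+1}\qquad\text{for }1\le t<T.
\end{equation}

\item We claim that for $0\le t<T$,
\begin{equation}\label{core}
\pi(y_t)\ge1+\frac\eta2\qquad\text{and}\qquad\pi(1-z_t)\le\frac\eta{2B}.
\end{equation}
The second inequality is trivial for $t\ge T$. If it holds at all times after
$t$, then \eqref{fav} yields $\pi(y_t)\ge1+\eta-LM^L\eta/(2B)=1+\eta/2$. By
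\eqref{gap} and Chebyshev's inequality, it follows that
$\pi(1-z_t)\le(2\lambda B/\eta)^2$. This is at most $\eta/(2B)$ if $\lambda_1$
is small. Thus \eqref{core} holds by backward induction, with no restriction on
$T$.

\item Let $W_t=\pi(w_t\one_{D_t})$. For $1\le t<T$, put $f=N_tz_t\one_{D_t}$.
Then $0\le f\le1$, and $\pi(f)\le\pi(D_t)\wedge\rho_1W_t$ by \eqref{sub}.
Reversibility, the definition of $z_t$ and \eqref{gap} give
\[
\pi(y_tPf)=\pi(fPy_t)\ge\pi(f),\qquad\|Pf\|^2\le\pi(f)^2+\lambda^2\pi(f).
\]
The bracket in \eqref{repro} is at least $Pf\wedge\theta\ge Pf-(Pf)^2/\theta$.
Using \eqref{sub} again, we obtain
\begin{align*}
\E\{W_{t+1}\mid D_1,\dots,D_t\}
&\ge\pi(S_tw_{t+1}\one_{D_t})+\pi(f)-\frac B\theta\|Pf\|^2\\
&\ge\rho_1W_t\Bigl[1-\frac B\theta\bigl(\pi(D_t)+\lambda^2\bigr)\Bigr].
\end{align*}
We choose $a_*<1/(2B)$ and $\lambda_1$ so small that the last expression is at
least $\frac12(\rho+\rho_1)W_t$ whenever $\pi(D_t)\le a_*$.

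\item Given $D_1,\dots,D_t$, the variable $W_{t+1}$ is a sum of independent
terms in $[0,BK/n]$. Lemma~\ref{l_conc} shows that on $\{\pi(D_t)\le a_*\}$,
\[
\fP\{W_{t+1}<\rho W_t\mid D_1,\dots,D_t\}\le\e^{-cnW_t}.
\]
Likewise $\E W_1\ge h_0\pi(y_0)\ge h_0$, so that
$\fP\{W_1<h_0/2\}\le\e^{-cnh_0}$. Suppose that $\pi(D_t)\le a_*$ for all $t\le
T$. Then $W_T\le Ba_*<\frac12\le\frac12h_0\rho^{T-1}$, so there is a first time
$t$ at which $W_t<\frac12h_0\rho^{t-1}$. Summing over this time bounds the
probability by $2\sum_{i\ge0}\exp\{-cnh_0\rho^i\}$. This is at most
$C\e^{-cnh_0}$ if $nh_0\ge1$. For $nh_0<1$ the assertion is trivial.\qedhere
\end{enumerate}
\end{proof}

\subsection{Two ordered paths}\label{ss_two}

We divide time into \emph{blocks} $(t\Delta,(t+1)\Delta]$, $t=0,1,\dots$. For
the voting rules $\Delta=1$, and block $t$ is the round leading from $\xi_t$ to
$\xi_{t+1}$. For the Glauber dynamics, $\Delta\in(0,1]$ is chosen below. We set
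$\rho=\e^{\kappa\Delta}$.

For $g\in[0,\frac12]$, let $\xi^g$ be the process in which, during block $0$
only, each threshold $F$ is replaced by
\begin{equation}\label{tilt}
F+gF(1-F).
\end{equation}
All these processes use the same initial configuration, clocks and marks, and
$\xi^0$ is the original process. Since \eqref{tilt} is nondecreasing in $F$ and
in $g$, we have $\xi^g_t\le\xi^{g'}_t$ at all times whenever $g\le g'$. Given
$T$ and $L$, let $\Omega^g$ be the event that $\xi^g$ remains in $\cD$ up to
time $(T+L+1)\Delta$.

\begin{prop}\label{p_two}
In the setting of Theorem~\ref{t_escape}, one can choose
$\Delta,L,\delta,\lambda_0$, depending only on $\kappa$ and $\gamma$, such that
the following holds for $b\lambda\le\lambda_0$ and large $n$. If $T\ge1$,
$h\ge40\rho^{-(T-1)}$ and $0\le g<g+h\le n^{-1/2}$, then
\[
\fP\bigl(\Omega^g\cap\Omega^{g+h}\bigr)\le C\e^{-cnh}+CT\e^{-cn}.
\]
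\end{prop}

\begin{proof}\hfill
\begin{enumerate}
\item \emph{Conditioning.} We call $\xi=\xi^g$ the lower path and
$\xi'=\xi^{g+h}$ the upper path. Let $\cG$ be the $\sigma$-field generated by
the clocks and the lower path up to time $(T+L+1)\Delta$. Given the clocks,
prescribing the lower path amounts to prescribing, for each mark, one of the
intervals $[0,p]$ or $(p,1]$. Here $p$ is the threshold of that update, which
is determined by the prescribed path. This is a product event. Hence,
\emph{given $\cG$, the marks are independent and uniform on their intervals}.
In particular, if an update has outcome $0$ in the lower path, then for
$p'\in[p,1]$,
\begin{equation}\label{cond}
\fP\{U\le p'\mid\cG\}=\frac{p'-p}{1-p}.
\end{equation}

For each dynamics, we shall construct a $\cG$-measurable environment and sets
$D_t\subset\{v:\xi'_{t\Delta}(v)\ne\xi_{t\Delta}(v)\}$ with two properties:
\begin{enumerate}
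\item[(a)] given $\cG$, the sets $D_t$ satisfy the two conditions of
Proposition~\ref{p_growth} with $h_0=h/40$;
\item[(b)] if $\delta\le\theta/2$, the probability that $\Omega^g$ occurs and
the environment is not favourable is at most $CT\e^{-cn}$.
\end{enumerate}
The parameters $\rho_1,\eta,\theta,M,L$ will depend only on $\kappa$ and
$\gamma$, with $\theta\le\frac18$. We then take $\delta=a_*\wedge(\theta/2)$.
On $\Omega^g\cap\Omega^{g+h}$ the two densities differ by at most
$\delta/b\le a_*$, so that $\pi(D_t)\le a_*$ for all $t\le T$. The assertion
thus follows from Proposition~\ref{p_growth}, applied conditionally on $\cG$.

\item \emph{Voting: property (a).} Fix $\rho_1\in(\rho,\frac32)$. At
$x=\frac12$, the pair $(F(1,x)-F(0,x),\,\partial_xF(i,x))$ equals
$(0,\frac32)$ for 3-Majority and $(\frac12,1)$ for 2-Choices. Hence we can
choose $\theta\le\frac18$, $s\in[0,\frac12]$ and $r\le\frac32$ with
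$r+s>\rho_1$ and
\[
F(1,x)-F(0,x)\ge s,\qquad\partial_xF(i,x)\ge r
\qquad\text{for }|x-\tfrac12|\le2\theta.
\]
Call $v$ \emph{good} at time $t$ if $|P\xi_t(v)-\frac12|\le\theta$. At a good
vertex, $F\in[\frac9{64},\frac{55}{64}]$. Thus $F(1-F)\ge\frac1{10}$, and the
threshold $p_t(v)$ of the lower path satisfies $1-p_t(v)\ge\frac1{16}$, also in
block $0$. Let
\[
I_t(v)=\frac{\one_{\{\xi_{t+1}(v)=0\}}}{1-p_t(v)}
\quad\text{if $v$ is good at time $t$},\qquad I_t(v)=0\quad\text{otherwise}.
\]
We set $R_t=rI_t$, $S_t=sI_t$, $N_t=1$ and $M=24$, and let $D_t$ be the whole
set of disagreements at time $t$.

Given $\cG$ and $D_1,\dots,D_t$, the events $\{v\in D_{t+1}\}$ depend on
distinct marks of block $t$, and are therefore independent. At a good vertex,
the upper threshold exceeds the lower one by at least $h/10$ if $t=0$, and by
at least $s\one_{D_t}(v)+r[P\one_{D_t}(v)\wedge\theta]$ if $t\ge1$. Now (a)
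follows from \eqref{cond}.

\item \emph{Voting: property (b).} Since
$\sum_{j\ge1}\rho_1^{-j}rs^{j-1}=r/(\rho_1-s)>1$, we can choose $L$ and $\eta$
with
\[
(1-\eta)\sum_{j=1}^L\rho_1^{-j}rs^{j-1}\ge1+\eta.
\]
Fix $t<T$ and let $\Pi_j=\pi(I_t\cdots I_{t+j-1})$, so that $\Pi_0=1$. For
\eqref{fav} it suffices that $\Pi_j\ge1-\eta$ for all $j\le L$.

Condition on the lower path up to time $t+j$, where $j<L$. The variables
$I_{t+j}(v)$ are then independent, and have mean $1$ at good vertices. If
$\xi_{t+j}\in\cD$, the other vertices have total measure at most
$\lambda^2/\theta^2$, by \eqref{local}. In this case, the conditional mean of
$\Pi_{j+1}$ is at least
\[
\Pi_j-16^L\lambda^2/\theta^2\ge\Pi_j-\eta/(2L),
\]
provided $\lambda_0$ is small. By Lemma~\ref{l_conc}, $\Pi_{j+1}$ deviates from
its conditional mean by more than $\eta/(2L)$ with probability at most
$2\e^{-cn}$. A union bound over $t$ and $j$ proves (b).

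\item \emph{Glauber dynamics: property (a).} Fix $\kappa_1\in(\kappa,\gamma)$
and set
\[
\rho_1=\e^{\kappa_1\Delta},\qquad
r=\frac{(1+\gamma)\sech^2(5\theta)}{\frac12+\theta}\le4,\qquad M=4.
\]
Consider the quantity
\begin{equation}\label{mean}
r\bigl(\tfrac12-\theta\bigr)\Delta\e^{-\Delta}
\sum_{j=1}^L\e^{-(1+\kappa_1)\Delta j}.
\end{equation}
As $L\to\infty$ and then $\theta,\Delta\to0$, it tends to
$(1+\gamma)/(1+\kappa_1)>1$. We fix $\theta\le\frac18$, $\Delta$, $L$ and
$\eta$ such that it is at least $1+3\eta$.

Call a vertex \emph{good} when its local density $x$ in the lower path
satisfies $|b(2x-1)|\le\theta$. At a good vertex $F(1-F)\ge\frac1{10}$, and for
large $n$ the lower threshold satisfies $|p-\frac12|\le\theta$, also in block
$0$. Moreover, with $y=b(2x-1)$ and $\ell\ge0$,
\begin{equation}\label{slope}
\begin{split}
F(x+\ell)-F(x)
&\ge\tfrac12\bigl[\tanh\bigl(y+2(1+\gamma)(\ell\wedge\theta)\bigr)-\tanh y\bigr]\\
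&\ge(1+\gamma)\sech^2(5\theta)\,(\ell\wedge\theta).
\end{split}
\end{equation}

Let $S_t(v)=N_t(v)$ be the indicator that the clock of $v$ does not ring in
block $t$. Let $R_t(v)=r$ if it rings exactly once in this block, $v$ is good
at that moment, and the outcome in the lower path is $0$. Otherwise let
$R_t(v)=0$. When $R_t(v)>0$, write $U$, $x$ and $p$ for the mark, the lower
local density and the lower threshold of this update. We define
\begin{align*}
D_1&=\{v:\ R_0(v)>0,\ U\le p+h/10\},\\
D_{t+1}&=\{v\in D_t:\ N_t(v)=1\}\cup
\bigl\{v:\ R_t(v)>0,\ U\le F\bigl(x+P(N_t\one_{D_t})(v)\bigr)\bigr\}.
\end{align*}
The two paths disagree on $D_1$ at time $\Delta$, by \eqref{tilt} and
monotonicity. If they disagree on $D_t$ at time $t\Delta$, then they disagree
on $\{v\in D_t:N_t(v)=1\}$ throughout block $t$. During that block, the upper
local densities therefore exceed the lower ones by at least
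$P(N_t\one_{D_t})$. It follows that the paths disagree on $D_{t+1}$ at time
$(t+1)\Delta$.

Given $\cG$ and $D_1,\dots,D_t$, membership in $D_{t+1}$ again depends on
distinct marks of block $t$. The two sets forming $D_{t+1}$ are disjoint. Thus
(a) follows from \eqref{cond} and \eqref{slope}.

\item \emph{Glauber dynamics: property (b).} Let $X_t(v)$ be the indicator that
$v$ rings exactly once in block $t$, with a mark exceeding $\frac12+\theta$.
Let $Y_t(v)$ be the indicator that $v$ rings in block $t$ while it is not good.
Then $R_t\ge r(X_t-Y_t)$, so the left-hand side of \eqref{fav} is at least
\begin{equation}\label{split}
\pi\Bigl(rX_t\sum_{j=1}^L\rho_1^{-j}N_{t+1}\cdots N_{t+j}\Bigr)-4L\pi(Y_t).
\end{equation}
The first term is an average of $n$ bounded independent variables with mean
\eqref{mean}. It is at least $1+2\eta$, except with probability $2\e^{-cn}$.

While the lower path is in $\cD$, \eqref{local} shows that the proportion of
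vertices which are not good is at most $(2b\lambda/\theta)^2$. This is at most
$\eta/(8L)$ if $\lambda_0$ is small. The rings at such vertices in block $t$,
counted until the lower path leaves $\cD$, are therefore dominated by a Poisson
variable of mean $n\eta/(8L)$. By Lemma~\ref{l_conc}, the probability that
$\Omega^g$ occurs and $4L\pi(Y_t)>\eta$ is at most $\e^{-cn}$. Together with
\eqref{split} and a union bound over $t$, this proves (b).\qedhere
\end{enumerate}
\end{proof}

\subsection{Escape of a single path}\label{ss_one}

Perturbations with $g\le n^{-1/2}$ change the law of the process only
moderately. On the other hand, among many such perturbed paths, typically at
most one remains in $\cD$. These two facts replace the Gaussian small-ball
estimate of \cite{BG}.

\begin{proof}[Proof of Theorem~\ref{t_escape}]
By adjusting $C$, we may assume that $n$ is large and that $T=\lfloor
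t/\Delta\rfloor-L-1\ge1$. We may also assume $t\le\kappa^{-1}\log n$, since at
that time the second term in \eqref{escape} already dominates. Let
\[
h=\max\bigl\{40\rho^{-(T-1)},\,n^{-9/10}\bigr\},\qquad
J=\bigl\lfloor1/(h\sqrt n)\bigr\rfloor.
\]
The paths $\xi^{kh}$, $0\le k\le J$, are ordered. Hence the indices $k$ for
which $\Omega^{kh}$ occurs form an interval, and
\[
\sum_{k=0}^J\one_{\Omega^{kh}}
\le1+\sum_{k=0}^{J-1}\one_{\Omega^{kh}\cap\Omega^{(k+1)h}}.
\]
Lemma~\ref{l_tilt} gives $\fP(\Omega^{kh})\ge\e^{-1}\fP(\Omega^0)^2$ for $k\le
J$. We take expectations, divide by $J+1\ge1/(h\sqrt n)$ and apply
Proposition~\ref{p_two}. This yields
\[
\e^{-1}\fP(\Omega^0)^2\le h\sqrt n+C\e^{-cn^{1/10}}+CT\e^{-cn}
\le C\bigl(\sqrt n\,\e^{-\kappa t}+n^{-2/5}\bigr).
\]
Since $\{\tau_\cD>t\}\subset\Omega^0$, the theorem follows.
\end{proof}

\section{The motion after the escape}\label{s_after}

Outside $\cD$, the mean-field drift dominates the error caused by the graph. In
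Section~\ref{ss_cons} we deduce the results on voting. For the Ising model, we
show in Section~\ref{ss_app} that the magnetization approaches a stable value,
and in Section~\ref{ss_relax} that the initial configuration is then forgotten.

\subsection{Approach to consensus}\label{ss_cons}

Estimates of the following kind are standard, see \cite{CERRS,SS2}.

\begin{lemma}\label{l_drift}
For both voting rules, $\E\{a_{t+1}\mid\xi_t\}\le a_t(3a_t-2a_t^2+3\lambda)$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_t$, $a=a_t$ and $f=P\xi-a$. Then $\pi(f)=0$,
$\|f\|^2\le\lambda^2a$ and $|\pi(\xi f)|=|\pi((\xi-a)f)|\le\lambda a$. For
3-Majority, Taylor's formula and $|\partial_x^2F|\le6$ bound the expectation by
$3a^2-2a^3+3\|f\|^2$. For 2-Choices, the expectation equals
\[
3a^2-2a^3+\|f\|^2-2\pi(\xi f^2)+2(1-2a)\pi(\xi f).
\]
In both cases the excess over $3a^2-2a^3$ is at most $3\lambda a$.
\end{proof}

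\begin{proof}[Proof of Theorem~\ref{t_cons}]\hfill
\begin{enumerate}
\item Define $\kappa$ by $1/(2\kappa)=\alpha+\eps/4$, and take $\delta$ and
$\lambda_0$ from Theorem~\ref{t_escape}. Then
\[
\fP\{\tau_\cD>(\alpha+\eps/2)\log n\}\le C(n^{-\kappa\eps/8}+n^{-1/5}).
\]
We restart the process at $\tau_\cD$. By symmetry, we may assume that its
density is then below $(1-\delta)/2$.

\item Let $\bar a=\e^{-8/\eps}/6$, and decrease $\lambda_0$ so that
$\lambda_0\le\bar a\wedge(\delta/12)$. For $a_t\le(1-\delta)/2$,
Lemma~\ref{l_drift} gives $\E\{a_{t+1}\mid\xi_t\}\le(1-\delta/4)a_t$. By
Lemma~\ref{l_conc}, we then have
\[
a_{t+1}-\bar a/2\le(1-\delta/4)(a_t-\bar a/2),
\]
except with conditional probability $2\e^{-cn}$. Hence there is a constant
$t_1$ such that, with probability at least $1-2n\e^{-cn}$, we have $a_t\le\bar
a$ for $t_1\le t\le n$.

\item For $a_t\le\bar a$, Lemma~\ref{l_drift} gives
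$\E\{a_{t+1}\mid\xi_t\}\le\e^{-8/\eps}a_t$. With
$t_2=t_1+\lceil\frac\eps4\log n\rceil$, it follows that
\[
\E\bigl\{a_{t_2}\one_{\{a_t\le\bar a\text{ for }t_1\le t<t_2\}}\bigr\}\le n^{-2}.
\]
A nonzero density is at least $1/(Kn)$, so
$\fP\{a_{t_2}\ne0\}\le K/n+2n\e^{-cn}$. This proves \eqref{cons} for $j=1$,
with $c_0=\kappa\eps/16$. The bound is uniform in the initial configuration,
and the Markov property extends it to all $j$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_lower}]
The density $a_t$ is a function of the independent initial values and marks.
Resampling one of them changes at most one vertex at first, so the two
resulting paths are ordered. Let $Z_j$ be the measure of their set of
disagreements $j$ rounds later. Then $Z_0\le K/n$. For 3-Majority we have
$\partial_xF\le\frac32$. For 2-Choices we have $\partial_xF\le2$ and
$F(1,x)-F(0,x)\le\frac12$. Therefore $Z_{j+1}$ has conditional mean at most
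$\Lambda Z_j$ and conditional variance at most $K\Lambda Z_j/n$. By induction,
$\E Z_j^2\le CK^2\Lambda^{2j}/n^2$. The Efron--Stein inequality now gives
\[
\Var(a_t)\le n\sum_{j=0}^tCK^2\Lambda^{2j}/n^2\le CK^2\Lambda^{2t}/n.
\]
Since $\E a_t=\frac12$ by symmetry, $\fP\{\tcons\le t\}\le4\Var(a_t)$.
\end{proof}

\subsection{Approach to a phase}\label{ss_app}

We now assume the hypotheses of Theorem~\ref{t_ising}, and shall decrease
$\lambda_0=\lambda_0(\gamma)\le1$ several times. Since
$n/d=\operatorname{tr}P^2\le1+n\lambda^2$ and $d\le n/2$, we have
$\lambda^2\ge1/(2d)$. Hence
\begin{equation}\label{small}
\beta^2d\le2\lambda_0^2\qquad\text{and}\qquad b\le\sqrt n.
\end{equation}
Let $\nabla_vf(\xi)$ be the value of $f$ with $\xi(v)$ set to $1$, minus its
value with $\xi(v)$ set to $0$. Let $y=b(2P\xi-1)$ be the local field and
$p_u=\frac12(1+\tanh y(u))$. The generator of the dynamics is
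\[
\cL f=\sum_u\bigl(p_u-\xi(u)\bigr)\nabla_uf,
\]
and \eqref{local} becomes $\|y-bm\|\le b\lambda$.

Let $m^\star=m^\star(b)$ be the positive solution of $\tanh(bm)=m$. There are
$\zeta,\omega>0$, depending only on $\gamma$, such that
\begin{equation}\label{stable}
m^\star\ge8\zeta,\qquad b\sech^2\bigl(b(m^\star-4\zeta)\bigr)\le1-2\omega
\qquad\text{for all }b\ge1+\gamma.
\end{equation}
Indeed, $m^\star$ is continuous and increasing in $b$, so that
$b\sech^2(bm^\star/2)\to0$ as $b\to\infty$. On compact sets of $b$, we use
continuity and the inequality $b\sech^2(bm^\star)<1$, which follows from strict
concavity. We define the sets
\[
\cA_i=\{\xi:\ m\ge m^\star-i\zeta\},\qquad i=1,2,3.
\]

\begin{lemma}\label{l_phase}
There is a $c=c(\gamma)>0$ such that for $i=1,2$ and every initial
configuration in $\cA_i$,
\begin{equation}\label{stay}
\fP\{\xi_s\notin\cA_{i+1}\text{ for some }s\le t\}\le(1+nt)\e^{-cn}.
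\end{equation}
Moreover, there is a time $t_0=C(\gamma,q)\log n$ such that for large $n$ and
every initial configuration,
\begin{equation}\label{reach}
\fP\{|m_{t_0}|<m^\star-2\zeta\}\le n^{-q-1}.
\end{equation}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}
\item Take $\delta$ from Theorem~\ref{t_escape} with $\kappa=\gamma/2$.
Decrease it so that $\delta\le4\zeta$ and
$\tanh(\delta/2)>\delta/(2+2\gamma)$. On the interval
$I=[\delta/(2b),m^\star-\zeta]$, the function $\tanh(bm)-m$ is concave. Its
values at the two endpoints are at least $\tanh(\delta/2)-\delta/(2+2\gamma)$
and $2\omega\zeta$, respectively. Thus there is a
$\chi=\chi(\gamma)\in(0,\frac18]$ such that, for small $\lambda_0$,
\[
\cL m=\pi(\tanh y)-m\ge\tanh(bm)-m-b\lambda\ge8\chi\qquad\text{if }m\in I.
\]
The magnetization makes jumps $\pm2/n$ at total rate at most $n$. Using
$\e^z\le1+z+z^2$ for $|z|\le1$, we obtain
\begin{equation}\label{super}
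\cL\e^{-\chi nm}\le-4\chi^2n\,\e^{-\chi nm}\qquad\text{if }m\in I.
\end{equation}

\item Let $\psi=\exp\{-\chi n[m-m^\star+(i+1)\zeta]\}$. Then $\psi\ge1$ outside
$\cA_{i+1}$, and $\psi\le\e^{-\chi\zeta n}$ on $\cA_i$. By \eqref{super},
$\cL\psi\le0$ on $\cA_{i+1}\setminus\cA_1$, while $\cL\psi\le
n\e^{-\chi\zeta n}$ on $\cA_1$. Dynkin's formula, stopped at the first exit
from $\cA_{i+1}$, gives \eqref{stay}.

\item Theorem~\ref{t_escape} and the Markov property yield
$\fP\{\tau_\cD>j\kappa^{-1}\log n\}\le(Cn^{-1/5})^j$. We fix an integer
$j>5(q+2)$. By symmetry, assume that $m>\delta/b$ at time $\tau_\cD$. If the
configuration is not yet in $\cA_1$, then $m\in I$. By \eqref{super}, the
process $\exp\{4\chi^2ns-\chi nm_{\tau_\cD+s}\}$ is a supermartingale until $m$
leaves $I$. Hence $m$ leaves $I$ at the lower end with probability at most
$\e^{-\chi n\delta/(2b)}$, which is at most $\e^{-c\sqrt n}$ by \eqref{small}.
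It remains in $I$ for a time $1/\chi$ with probability at most
$\e^{-3\chi n}$. In all other cases the path enters $\cA_1$, and \eqref{stay}
applies. This proves \eqref{reach} for a suitable $C(\gamma,q)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Relaxation within a phase}\label{ss_relax}

Let $\nu_t^+$ and $\nu_t^-$ be the laws at time $t$ of the process started with
all values equal to $1$, respectively $0$.

\begin{prop}\label{p_relax}
For every initial configuration in $\cA_2$ and all $t\ge0$,
\[
\bigl\|\fP\{\xi_t\in\cdot\}-\nu_t^+\bigr\|_{\rm TV}
\le n^{3/2}\bigl[\e^{-2\omega t}+(1+nt)\e^{-cn}\bigr]^{1/2}.
\]
\end{prop}

\begin{proof}\hfill
\begin{enumerate}
\item For a function $f$ of the configuration, let $f_t=\e^{t\cL}f$,
$g_v=\nabla_vf_t$ and $\Gamma_t=\sum_vg_v^2$. Let $\xi^v$ denote $\xi$ flipped
at $v$, and set $Q_{uv}=\nabla_vp_u\ge0$. Neither $p_v$ nor $g_v$ depends on
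$\xi(v)$, and $\nabla_vg_u=\nabla_ug_v$. The product rule
$\nabla_v(\phi\psi)(\xi)=\phi(\xi)\nabla_v\psi(\xi)+\psi(\xi^v)\nabla_v\phi(\xi)$
therefore gives
\[
\partial_tg_v(\xi)=\cL g_v(\xi)-g_v(\xi)+\sum_uQ_{uv}(\xi)\,g_u(\xi^v).
\]
Let $r_u=|p_u-\xi(u)|$ be the flip rate at $u$. We have
\[
\cL(g_v^2)=2g_v\cL g_v+\sum_ur_u(\nabla_ug_v)^2,\qquad
|g_u(\xi^v)-g_u(\xi)|=|\nabla_ug_v|.
\]
Moreover,
$2Q_{uv}|g_v||\nabla_ug_v|-r_u(\nabla_ug_v)^2\le Q_{uv}^2g_v^2/r_u$. Summing
over $u$ and $v$, we obtain
\begin{equation}\label{bochner}
\partial_t\Gamma_t\le\cL\Gamma_t+
\Bigl(-2+2\|Q\|_{\rm op}+\max_v\sum_u\frac{Q_{uv}^2}{r_u}\Bigr)\Gamma_t.
\end{equation}

\item Flipping a neighbour of $u$ changes $y(u)$ by $2\beta$, and
$|(\log\sech^2)'|\le2$. Thus, with $k=b\sech^2y$,
\[
Q_{uv}\le\e^{4\beta}k(u)P(u,v),\qquad
r_u\ge p_u(1-p_u)=\tfrac14\sech^2y(u).
\]
The last term in the parenthesis in \eqref{bochner} is therefore at most
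$4\e^{8\beta}\beta^2d$. By \eqref{gap},
$\|kP\phi\|\le(\|k\|+b\lambda)\|\phi\|$ for every $\phi$. Since $Q$ has
nonnegative entries, it follows that
\[
\|Q\|_{\rm op}\le\e^{4\beta}(\|k\|+b\lambda).
\]
On $\cA_3$, the vertices with $y(u)<b(m^\star-4\zeta)$ have measure at most
$\lambda^2/\zeta^2$. We have $k\le b$ at these vertices, and $k\le1-2\omega$ at
all others by \eqref{stable}. Hence $\|k\|\le1-2\omega+b\lambda/\zeta$. In view
of \eqref{small}, a small enough $\lambda_0$ ensures
\begin{equation}\label{contract}
\partial_t\Gamma_t\le\cL\Gamma_t-2\omega\Gamma_t\qquad\text{on }\cA_3.
\end{equation}

\item Assume $0\le f\le1$, so that $\Gamma_s\le n$ for all $s$. By
\eqref{contract}, the process $\e^{-2\omega s}\Gamma_{t-s}(\xi_s)$, $0\le s\le
t$, is a submartingale until the path leaves $\cA_3$. With \eqref{stay}, this
gives
\[
\Gamma_t\le n\bigl[\e^{-2\omega t}+(1+nt)\e^{-cn}\bigr]\qquad\text{on }\cA_2.
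\]
Any configuration in $\cA_2$ can be turned into the constant configuration $1$
by at most $n$ upward flips, all within $\cA_2$. Each flip changes $f_t$ by at
most $\max_{\cA_2}\sqrt{\Gamma_t}$. Taking the supremum over $f$ proves the
assertion.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_ising}]
Let $t_1=(q+3)\omega^{-1}\log n$ and $\nu^\pm=\nu^\pm_{t_1}$. It suffices to
treat $t=t_0+t_1$, because for larger $t$ we may take the law at time
$t-t_0-t_1$ as initial distribution. Set
\[
p=\tfrac12\bigl(1+\fP\{\xi_{t_0}\in\cA_2\}-\fP\{1-\xi_{t_0}\in\cA_2\}\bigr).
\]
By \eqref{reach}, Proposition~\ref{p_relax} and symmetry,
\begin{equation}\label{final}
\bigl\|\fP\{\xi_t\in\cdot\}-p\nu^+-(1-p)\nu^-\bigr\|_{\rm TV}=O(n^{-q-1}),
\end{equation}
uniformly in the initial distribution. If this distribution is symmetric, then
$p=\frac12$. Since $\mu$ is symmetric and invariant, we get in particular
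\[
\bigl\|\mu-\tfrac12(\nu^++\nu^-)\bigr\|_{\rm TV}=O(n^{-q-1}),
\]
and \eqref{mixing} follows. By \eqref{stay}, $\nu^\pm$ gives mass
$1-O(n^{-q-1})$ to $\{\pm m>0\}$. Restricting the last display to these two
sets shows that $\|\mu^\pm-\nu^\pm\|_{\rm TV}=O(n^{-q-1})$. Thus \eqref{final}
implies \eqref{mixture}.
\end{proof}

\begin{remark}\label{r_lower}
Since $Q_{uv}\le bP(u,v)$, inequality \eqref{bochner} also gives
$\partial_t\Gamma_t\le\cL\Gamma_t+2b\Gamma_t$ on the whole state space. For
$f=m$ this yields $\Gamma_t\le4\e^{2bt}/n$. For the uniform start we have $\E
m_t=0$. Splitting the variance into its initial and martingale parts, we find
\[
\Var(m_t)\le\tfrac14\max\Gamma_t+\int_0^t\max\Gamma_s\,\mathrm ds
\le3\e^{2bt}/n.
\]
By \eqref{reach}, $\mu$ is concentrated on $\{|m|\ge6\zeta\}$. Hence mixing
from the uniform start takes a time of at least $(2b)^{-1}\log n-O(1)$.
\end{remark}

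\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}
\setcounter{equation}{0}

We first recall the inequalities of Hoeffding and Chernoff in the form used
above, see \cite{Ho,BLM}.

\begin{lemma}\label{l_conc}
Let $X$ be a sum of $n$ independent variables with values in $[0,B/n]$. Then
for $s\in(0,1)$ and $0\le x\le\E X$,
\[
\fP\{|X-\E X|\ge s\}\le2\e^{-2ns^2/B^2},\qquad
\fP\{X<(1-s)x\}\le\e^{-s^2nx/(2B)}.
\]
A Poisson variable of mean $x$ exceeds $2x$ with probability at most
$\e^{-x/3}$.
\end{lemma}

The second lemma bounds the effect of the perturbation \eqref{tilt} on the law
of the paths.

\begin{lemma}\label{l_tilt}
For $g\in[0,\frac12]$ and every measurable set $A$ of paths on a bounded time
interval,
\[
\fP\{\xi^0\in A\}^2\le\e^{ng^2}\,\fP\{\xi^g\in A\}.
\]
\end{lemma}

\begin{proof}
Consider the joint law of the clocks and the outcomes of the updates. Let $Z$
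be the density of this law for $\xi^0$ with respect to that for $\xi^g$. It is
a product of one factor for each update in block $0$. Consider an update with
thresholds $p$ and $p'=p+gp(1-p)$. If $p\in\{0,1\}$, its factor is $1$.
Otherwise, under the law of $\xi^g$ and given the clocks and the earlier
outcomes, its factor has second moment
\[
\frac{p^2}{p'}+\frac{(1-p)^2}{1-p'}=1+\frac{(p'-p)^2}{p'(1-p')}\le1+g^2,
\]
because $p'\ge p$ and $1-p'\ge(1-p)/2$. The number of updates in block $0$ is
either $n$, or a Poisson variable of mean $n\Delta\le n$. In both cases $Z$ has
second moment at most $\e^{ng^2}$. The Cauchy--Schwarz inequality completes the
proof.
\end{proof}

\end{document}
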